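\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{\bf Remark}[section]
\numberwithin{equation}{section}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ii}{\mathbf{i}}

\begin{document}
\title[Full dimensional KAM tori for infinitely many bodies]{The Existence of Full Dimensional KAM Tori for the Newtonian Problem with Infinitely Many Bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct invariant tori of full dimension for the planar Newtonian problem
\[
\ddot q_n=\sum_{j\neq n}m_j\frac{q_j-q_n}{|q_j-q_n|^3}
\]
with infinitely many bodies. Any finite number of the masses may be prescribed freely. The others need only be small and satisfy
\[
m_n\leq e^{-\ln^{\sigma}n}
\]
for some $\sigma>2$. The semi-major axes grow like a power of $n$, and every Keplerian ellipse carries two independent frequencies. The proof adapts the logarithmic weights that Cong introduced for the nonlinear Schr\"odinger equation (Math. Ann. 390 (2024), 671--719).
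\end{abstract}

\maketitle

\section{Introduction and main results}
The stability of planetary systems was one of the first motivations of KAM theory. Arnold \cite{A} found invariant tori of maximal dimension for two planets in the plane, and Robutel \cite{R} treated two planets in space. The theorem for any finite number of planets is due to Herman and F\'ejoz \cite{F04} and to Chierchia--Pinzari \cite{CP}. In these results the smallness condition on the masses depends on the number of planets, so one cannot let that number tend to infinity. This leaves the following question:
\vskip8pt
{\it Does the Newtonian problem with infinitely many bodies of positive mass have full dimensional invariant tori, and how slowly may the masses decay?}
\vskip8pt
As far as we know, no such torus has been constructed for any rate of decay. We answer the first part of the question for the planar problem
\begin{equation}\label{newton}
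\ddot q_n=\sum_{j\neq n}m_j\frac{q_j-q_n}{|q_j-q_n|^3},\qquad q_n\in\mathbb{C},
\end{equation}
with masses that may decay more slowly than any stretched exponential.

We label the bodies by $\{0,1,\dots,p\}\cup\{N_0,N_0+1,\dots\}$, and sums over bodies run over this set. The first $p+1$ bodies form the \emph{core}, and the others are the \emph{planets}. The gap in the labels is a convenient way to say that the planets are light and far away. Put
\[
M_n=\sum_{i\leq n}m_i,\qquad M_n^-=M_n-m_n,\qquad x_n=q_n-\frac1{M_n^-}\sum_{i<n}m_iq_i\quad(n\geq1).
\]
The $x_n$ are the Jacobi vectors. We regard $(x_n,\dot x_n)$ as a state of the Kepler problem $\ddot x=-M_nx/|x|^3$. It then has a semi-major axis $a_n$, an eccentricity $e_n$, a mean anomaly $\ell_n$ and a longitude of pericentre $\varpi_n$. Infinite products carry the product topology.

Our main result is the following.
\begin{thm}\label{main}
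Let $\sigma>2$, $A\geq20$, $p\geq2$ and $m_0,\dots,m_p>0$. There is $N_*$ such that, for every integer $N_0\geq N_*$ and all masses
\begin{equation}\label{mass}
0\leq m_n\leq e^{-\ln^{\sigma}n},\qquad n\geq N_0,
\end{equation}
equation \eqref{newton} has an invariant torus $\mathcal{E}$, with barycentre at rest, such that:\\
(1). there are no collisions on $\mathcal E$, and for all $n\geq N_0$
\[
|n^{-A}a_n-1|\leq n^{-2},\qquad \tfrac12n^{-2}\leq e_n\leq\tfrac32n^{-2};
\]
(2). $\mathcal E$ is full dimensional: the angles $(\ell_n,\varpi_n)_{n\geq1}$ map it homeomorphically onto the product of all their circles;\\
(3). the flow on $\mathcal E$ is conjugate to a linear flow with rationally independent frequencies. As $n\to\infty$, the two frequencies of planet $n$ are of order $n^{-3A/2}$ and $n^{-7A/2}$.
\end{thm}

In particular, every $q_n(t)$ is a Bohr almost periodic function.

\begin{rem}
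Apply the theorem with an exponent $\sigma'\in(2,\sigma)$. It then covers every system in which the $j$-th planet, $j\geq1$, has mass at most $\epsilon e^{-\ln^{\sigma}j}$, where $\epsilon$ depends only on $\sigma$, $A$ and the masses of the core. Zero masses are allowed. So for finite systems we obtain a smallness condition that does not depend on the number of planets.
\end{rem}

\begin{rem}
The frequencies of planet $n$ are chosen in a square, outside a subset of relative measure $O(n^{-A})$. Hence there are uncountably many such tori.
\end{rem}

Full dimensional tori in infinite dimension were first obtained for systems of oscillators, by Fr\"ohlich--Spencer--Wayne \cite{FSW} and P\"oschel \cite{P90}; see also \cite{CPe,CGP}. The works closest to our question are those of Dolgopyat--Fayad--Paradela \cite{DFP}, on infinitely many weakly interacting particles, and of Cong--Ding--Zhang--Zhao \cite{CDZZ}, on long range interactions. To our knowledge they do not cover \eqref{newton}.

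For the nonlinear Schr\"odinger equation, P\"oschel \cite{P02} added one mode at a time, which requires a very fast decay of the actions. Bourgain \cite{B} treated all modes together, under a Diophantine condition of product form, and reached the decay $e^{-\sqrt{|n|}}$; see also \cite{CLSY,BMP}. Cong \cite{C} lowered it to $e^{-\ln^{\sigma}|n|}$ with $\sigma>2$.

We take our key idea from \cite{C}. If mode $n$ has weight $\ln^\sigma n$, a monomial of total weight $B$ involves few distinct modes. Its divisor is then at least
\begin{equation}\label{idea}
\exp\left\{-CB/\ln^{\sigma-1}B\right\}.
\end{equation}
When $\sigma>2$, this can be paid for by a summable loss of weight.

Three features of \eqref{newton} need further arguments.
\begin{itemize}
\item The Kepler problem is degenerate. The second frequency of each planet is created by the perturbation itself.
\item Both frequencies of planet $n$, and their dependence on the actions, tend to zero as $n\to\infty$.
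\item The acceleration of a planet does not contain its own mass. The disturbance of a distant planet by the inner bodies is as large as its slow frequency, however light that planet is.
\end{itemize}

We deal with these as follows. In the equation of planet $n$ we give weight $\ln^\sigma i$ to every planet $i\neq n$, and the mass $m_i$ pays for it. The index $n$ itself is free. This is modelled on the special role of the largest index in the norms of \cite{B,C}.

We then use \eqref{idea} twice. Its first use, as in \cite{C}, is to make the Newton iteration converge. Its second use is to remove the degeneracy. By \eqref{idea}, every harmonic of the inner system whose size exceeds a fixed power of $1/n$ is \emph{fast} compared with planet $n$. So the inner system can be averaged out to any fixed order without meeting a resonance. By rotation invariance, what remains is integrable, and its precession is governed by the mean moment of inertia of the inner bodies. Planet $n$ then joins the Newton iteration, with an error far below every power of $n$ that it costs.

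Outside the core we use reversibility instead of the symplectic structure, as in Moser \cite{M} and Sevryuk \cite{S}. This is why no lower bound on the masses is needed. The core is treated by classical hierarchical averaging, as in \cite{L,F02} for three bodies.

We end with the limits of the result. It concerns the planar problem, with widely spaced orbits. We make no claim about the stability of the tori. Masses with power law decay, the analogue of Kuksin's problem \cite{K} for PDEs, are not reached.

\section{The norm of the vector field}
Below, $C$ and $c$ are positive constants that depend only on $\sigma,A,p,m_0,\dots,m_p$. We always assume that $N_0$ is large in terms of these data.

We group the variables into \emph{blocks}, labelled by $\{1\}\cup\{n\geq N_0\}$. Block $1$ describes the whole core. Its $2p$ angles $\theta_1$ and $2p$ actions $y_1$ are those of Lemma \ref{core}, with $\beta=N_0^{-1/(2c_*)}$. That lemma also provides a vector $\omega_1$ and a constant $\rho_0\leq1/10$. For a planet we put $\theta_n=(\ell_n,\varpi_n)$ and $y_n=(\xi_n,\eta_n)$, where
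\begin{equation}\label{scal}
a_n=n^A(1+n^{-2}\xi_n),\qquad e_n=n^{-2}(1+\eta_n).
\end{equation}

The reflection $(q,\dot q)\mapsto(\bar q,-\dot{\bar q})$ acts by $(\theta,y)\mapsto(-\theta,y)$. A rotation of the plane adds the same constant to all the angles of type $\varpi$. We call a vector field \emph{symmetric} if it is real and rotation invariant, its $\theta$-components are even in $\theta$, and its $y$-components are odd in $\theta$. The vector field of \eqref{newton} is symmetric. We call a change of variables symmetric if it is real and commutes with the reflection and the rotations. Such changes preserve symmetric fields.

Consider series
\[
f=\sum_{k,\alpha}f_{k\alpha}\,y^{\alpha}e^{\ii k\cdot\theta}
\]
over finitely supported multi-indices. We write $|\cdot|$ for the $\ell^1$ norm of a multi-index, and $\langle f\rangle$ for the part of $f$ with $k=0$. The \emph{support} of a monomial is $S=\{n:(k_n,\alpha_n)\neq0\}$. For a finite set $T$ of blocks, a number $\rho>0$ and radii $b=(b_n)$, define
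\begin{equation}\label{norm}
\begin{split}
w_T(k,\alpha)&=\sum_n\frac{|k_n|}{n^2}+\sum_{n\in S\setminus T}\ln^{\sigma}n,\\
\|f\|_T&=\sum_{k,\alpha}|f_{k\alpha}|\,e^{\rho w_T(k,\alpha)}\prod_nb_n^{|\alpha_n|}.
\end{split}
\end{equation}
For vector valued $f$ we take the maximum over the components. We abbreviate $w_T(k)=w_T(k,0)$. These are Banach algebra norms, and for $T'\subset T$
\begin{equation}\label{free}
\|f\|_T\leq\|f\|_{T'}\leq\|f\|_T\prod_{n\in T\setminus T'}e^{\rho\ln^\sigma n}.
\end{equation}
The $n$-th block $F_n=(F_n^\theta,F_n^y)$ of a vector field is always measured by $\|F_n\|:=\|F_n\|_{\{n\}}$. We write $\bar f$ for the series that is the complex conjugate of $f$ at real points. It has the same norms as $f$.

\begin{lem}(\textbf{Composition})\label{comp}
Let $0<\delta<\rho$ and $b_n'\leq b_n$. Denote by $\|\cdot\|$ and $\|\cdot\|'$ the norms with parameters $(\rho,b)$ and $(\rho-\delta,b')$. Let $F$ have finitely many nonzero blocks.

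{\rm(i)} If $\|F_n^\theta\|'\leq\delta n^{-2}$ and $\|y_n+F_n^y\|'\leq b_n$ for all $n$, then
\[
\|f\circ(\id+F)\|_T'\leq\|f\|_T.
\]

{\rm(ii)} If $\|F_n^\theta\|'\leq\tau\delta n^{-2}$ and $\|F_n^y\|'\leq\tau(b_n-b_n')$ for all $n$, then
\[
\|Df\cdot F\|_T'\leq\tau\|f\|_T.
\]
If moreover $\tau\leq1/2$, then $\|f\circ(\id+F)-f\|'_T\leq2\tau\|f\|_T$.

{\rm(iii)} Let $\Gamma_n$ keep the monomials with $w_{\{n\}}\leq B$. Then
\[
\|f-\Gamma_nf\|'_{\{n\}}\leq e^{-\delta B}\|f\|_{\{n\}}.
\]
\end{lem}
\begin{proof}
For (i) it suffices to take a monomial $f=y^\alpha e^{\ii k\cdot\theta}$, with support $S$. Only the $F_n$ with $n\in S$ enter the composition, and $\|F_n\|'_{S\cup T}\leq\|F_n\|'$ for these $n$. Hence
\[
\|f\circ(\id+F)\|'_{S\cup T}\leq\prod_{n\in S}b_n^{|\alpha_n|}e^{\rho|k_n|/n^2}.
\]
By \eqref{free}, passing from $S\cup T$ to $T$ costs at most $\prod_{n\in S\setminus T}e^{\rho\ln^\sigma n}$. The product of the two bounds is $\|f\|_T$.

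For (ii), part (i) shows that $t\mapsto f\circ(\id+tF)$ is holomorphic and bounded by $\|f\|_T$ for $|t|<1/\tau$. Apply Cauchy's estimates. Part (iii) follows from the definition.
\end{proof}

The \emph{initial norms} are those with $\rho=\rho_0$, $b_1=N_0^{-60A}$, and $b_n=1/2$ for the planets. We put
\[
h_n=n^{-3A/2},\qquad \nu_n=\nu_n(\xi_n)=M_n^{1/2}a_n^{-3/2}.
\]

\begin{lem}(\textbf{Newtonian Vector Field})\label{field}
In the initial norms, the equations of the core are
\[
\dot\theta_1=\omega_1+y_1+P_1^\theta,\qquad\dot y_1=P_1^y,\qquad\|P_1\|\leq N_0^{-300A}.
\]
The equations of planet $n$ are
\begin{equation}\label{planet}
\dot\theta_n=(\nu_n,0)+P_n^\theta,\qquad\dot y_n=P_n^y,\qquad\|P_n\|\leq n^{5-2A}h_n.
\end{equation}
Moreover,
\begin{equation}\label{split}
P_n=J_nV_n+K_nV_n'+\bar K_n\bar V_n'+R_n,\qquad\|R_n\|\leq n^{8-3A}h_n,
\end{equation}
with the following properties.
\begin{itemize}
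\item $V_n$ and $V_n'$ depend only on block $n$. The scalars $J_n$ and $K_n$ depend only on earlier blocks.
\item $\|J_n\|_\emptyset\leq CN_0^2$, and $J_n\geq c$ at real points.
\item A rotation by the angle $t$ multiplies $K_n$ by $e^{2\ii t}$.
\item The $\varpi$-component of $\langle V_n\rangle$ is $\frac{3M_n}{4M_n^-}\,\nu_n^{-1}a_n^{-5}(1-e_n^2)^{-2}$.
\end{itemize}
\end{lem}
\begin{proof}
Put $x_0=0$. For bodies $i<n$, let
\[
z_{in}=x_i-\sum_{i\leq l<n}\frac{m_l}{M_l}x_l,\qquad t_{in}=\frac{z_{in}}{x_n}.
\]
Then $z_{in}$ is the position of body $i$ relative to the barycentre of the bodies before $n$. So $\sum_{i<n}m_iz_{in}=0$ and $q_n-q_i=x_n(1-t_{in})$. Define
\[
\mathcal F_{in}=\frac{q_n-q_i}{|q_n-q_i|^3}=\frac{x_n}{|x_n|^3}(1-t_{in})^{-1/2}(1-\bar t_{in})^{-3/2}.
\]
Equation \eqref{newton} gives, for all $n\geq1$,
\begin{equation}\label{jacobi}
\ddot x_n=-\frac{M_n}{M_n^-}\sum_{i<n}m_i\mathcal F_{in}+\sum_{j>n}m_j\Big(\mathcal F_{nj}-\sum_{i<n}\frac{m_i}{M_n^-}\mathcal F_{ij}\Big).
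\end{equation}

\textbf{1. Sizes of the terms.}
Let $\tilde m_i=m_ie^{\rho_0\ln^\sigma i}$ for a planet and $\tilde m_i=m_i$ for a core body. For a core body, omit $i$ from the set $T$ in the norms below. By \eqref{free}, removing $i$ from $T$ amounts to replacing $m_i$ by $\tilde m_i$. By \eqref{mass},
\begin{equation}\label{tail}
\sum_{j\geq n}\tilde m_jj^{3A}\leq n^{-400A}\qquad(n\geq N_0).
\end{equation}

For a planet, Kepler's equation gives $x_n=n^Ae^{\ii(\ell_n+\varpi_n)}(1+O(n^{-2}))$ in the norm $\|\cdot\|_{\{n\}}$. Therefore
\[
\|x_n^{\pm1}\|_{\{n\}}\leq n^{\pm A}(1+Cn^{-2}).
\]
For a core body, $\|x_i\|_\emptyset\leq CN_0^{1/2}$ by Lemma \ref{core}. Thus $\sum_l\frac{m_l}{M_l}\|x_l\|_\emptyset\leq N_0$. It follows that $\|z_{in}\|_{\{i\}}\leq i^A(1+Ci^{-2})$ for a planet $i$, and $\|z_{in}\|_\emptyset\leq2N_0$ for a core body $i$.

If $n$ is a planet and $i<n$ is a planet, then $(i/n)^{A-1}(1+Ci^{-2})\leq1$, so $\|t_{in}\|_{\{i,n\}}\leq i/n$. For a core body $i$ the bound is much smaller. In both cases
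\begin{equation}\label{gap}
\|t_{in}\|_{\{i,n\}}\leq1-\frac1n,\qquad\|\mathcal F_{in}\|_{\{i,n\}}\leq Cn^{2-2A}.
\end{equation}

\textbf{2. The core.}
For $n\leq p$, the terms of \eqref{jacobi} with $j\geq N_0$ have norm at most $CN_0^{-400A}$, by \eqref{tail} and \eqref{gap}. The other terms are those of the isolated core. The bound on $P_1$ follows from Lemma \ref{core}(a) and (c), with $M$ large.

\textbf{3. The acceleration of a planet.}
The second sum in \eqref{jacobi} has norm at most $Cn^{-400A}$. In the first sum we use
\[
(1-t)^{-1/2}(1-\bar t)^{-3/2}=1+\tfrac12t+\tfrac32\bar t+\tfrac38t^2+\tfrac34t\bar t+\tfrac{15}8\bar t^2+\cdots.
\]
The omitted terms have norm at most $4\|t\|^3(1-\|t\|)^{-2}$. The linear terms cancel in the sum over $i$. Also $\sum_i\tilde m_i\|z_{in}\|^3_{\{i\}}\leq CN_0^3$. Put
\[
J_n=\sum_{i<n}m_i|z_{in}|^2,\qquad K_n=\sum_{i<n}m_iz_{in}^2.
\]
Both have $\|\cdot\|_\emptyset\leq CN_0^2$, and $J_n\geq\frac{m_0m_1}{m_0+m_1}|x_1|^2\geq c$ at real points. We obtain
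\begin{equation}\label{quad}
\ddot x_n+\frac{M_nx_n}{|x_n|^3}=-\frac{M_n}{M_n^-}\frac{x_n}{|x_n|^3}\Big(\frac{3J_n}{4|x_n|^2}+\frac{3K_n}{8x_n^2}+\frac{15\bar K_n}{8\bar x_n^2}\Big)+O(n^{5-5A}).
\end{equation}
The right side has norm at most $Cn^{2-4A}$.

\textbf{4. The elements.}
Let $f_r$ and $f_t$ be the radial and transversal components of the right side of \eqref{quad}. Let $v$ and $E$ be the true and eccentric anomalies. Gauss's equations \cite{BC} read
\begin{align*}
\dot a&=\frac{2}{\nu\sqrt{1-e^2}}\big(f_re\sin v+f_t(1+e\cos v)\big),\\
\dot e&=\frac{\sqrt{1-e^2}}{\nu a}\big(f_r\sin v+f_t(\cos v+\cos E)\big),\\
\dot\varpi&=\frac{\sqrt{1-e^2}}{\nu ae}\Big(-f_r\cos v+f_t\frac{2+e\cos v}{1+e\cos v}\sin v\Big),\\
\dot\ell&=\nu-\frac{2|x|}{\nu a^2}f_r-\sqrt{1-e^2}\,\dot\varpi.
\end{align*}
In the variables \eqref{scal}, all coefficients of $f_r$ and $f_t$ have norm at most $Cn^{2+A/2}$. Together with \eqref{quad}, this proves \eqref{planet} and \eqref{split}.

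Finally, $V_n$ comes from $f_r=-\frac{3M_n}{4M_n^-}|x|^{-4}$ and $f_t=0$. We have
\[
d\ell=\frac{|x|^2\,dv}{a^2\sqrt{1-e^2}},\qquad|x|=\frac{a(1-e^2)}{1+e\cos v}.
\]
So the mean of $|x|^{-4}\cos v$ is $ea^{-4}(1-e^2)^{-5/2}$, which gives the last assertion.
\end{proof}

\section{KAM iteration}
\subsection{The parameters and the small divisors}
For $s\geq0$ we set:
\begin{itemize}
\item[] $N_{s+1}=N_s^{6/5}$;
\item[] $r_s=N_s^{-60A}$ and $\epsilon_s=N_s^{-300A}$;
\item[] $\delta_s=(\ln\ln N_s)^{-\sigma/2}$ and $\rho_{s+1}=\rho_s-602\delta_s$;
\item[] $B_s=900A\,\delta_s^{-1}\ln N_s$, so that $e^{-\delta_sB_s}=\epsilon_s^3$.
\end{itemize}
We have $\ln\ln N_s=\ln\ln N_0+s\ln\frac65$ and $\sigma>2$. So $\sum_s\delta_s\to0$ as $N_0\to\infty$, and we may assume that $\rho_s\geq\rho_0/2$ for all $s$.

A block $n$ is \emph{active} at stage $s$ if $n<N_s$. At stage $0$ only the core is active. The norms of stage $s$ have $\rho=\rho_s$, radius $r_s$ on the active blocks, and radius $1/2$ on the others. For $s=0$ these are the initial norms. Within one stage we drop the index $s$ and write $+$ for $s+1$.

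The frequencies will satisfy a condition of Bourgain's type:
\begin{equation}\label{dio}
|k\cdot\omega|\geq\prod_{n:\,k_n\neq0}\frac1{d_n(k_n)},
\end{equation}
where
\[
d_1(k_1)=N_0^{1/2}|k_1|^{2p+1},\qquad d_n(k_n)=n^{10A}|k_n|^3\quad(n\geq N_0).
\]

\begin{lem}\label{div}
Let $k\neq0$ be supported in the active blocks and satisfy \eqref{dio}.

{\rm(a)} If $w_\emptyset(k)\leq B$, then $|k\cdot\omega|\geq N^{-1}$.

{\rm(b)} If $w_{\{n\}}(k)\leq B$ for some active $n$, then $|k\cdot\omega|\geq N^{-11A}$.

In both cases $|k|\leq N^3$.
\end{lem}
\begin{proof}
In both cases $|k_i|\leq i^2B$ and $|k|\leq N^2B\leq N^3$. So $d_1\leq N^{1/2}B^{2p+1}$, and $d_i\leq i^{10A+6}B^3$ for a planet.

In case (a), Lemma \ref{count} bounds the logarithm of the product of the $d_i$ over the planets by
\[
\frac{CB}{\ln^{\sigma-1}B}\leq C(\ln\ln N)^{1-\sigma/2}\ln N=o(\ln N).
\]
Here we used $\sigma>2$ again. Thus $\prod d_i\leq N$. In case (b) there is at most one more factor, bounded by $N^{10A+6}B^3$.
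\end{proof}

We also have $B<\ln^\sigma N$. Therefore the truncation $\Gamma_n$ of Lemma \ref{comp}(iii) keeps only monomials supported in block $n$ and the active blocks.

\subsection{KAM iteration}
We say that \emph{stage $s$ is reached} if there are a symmetric change of variables $\Phi_s$ and real vectors $\omega_n$, $n<N_s$, with the following properties.
\begin{itemize}
\item[(H1)] $\Phi_s$ is the identity on the inactive blocks. Its active components $\Phi_s^n=(\theta_n+u_s^n,v_s^n)$ depend only on the active blocks. For all $f$ and $T$, the norm $\|f\circ\Phi_s\|_T$ of stage $s$ is at most the initial norm $\|f\|_T$.
\item[(H2)] In the new variables, the active blocks satisfy
\[
\dot\theta_n=\omega_n+y_n+P_n^\theta,\qquad\dot y_n=P_n^y,\qquad\|P_n\|\leq\epsilon_s.
\]
These $P_n$ may depend on all blocks.
\item[(H3)] Condition \eqref{dio} holds for all $k\neq0$ supported in the active blocks.
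\end{itemize}
By Lemmas \ref{field} and \ref{core}(b), stage $0$ is reached with $\Phi_0=\id$.

\begin{lem}\label{iter}
If stage $s$ is reached, then so is stage $s+1$, with the same $\omega_n$ for $n<N_s$. Moreover, in the norms of stage $s+1$,
\begin{align}
\|\Phi^n_{s+1}-\Phi^n_s\|&\leq\epsilon_s^{1/2}(1+\|u_s^n\|),&&n<N_s,\label{old}\\
\|u^n_{s+1}\|&\leq N_s^{6-2A},&&N_s\leq n<N_{s+1}.\label{new}
\end{align}
\end{lem}
\begin{proof}
The substitution $\id+F$ turns a vector field $X$ into the field $X^+$ given by
\begin{equation}\label{push}
X^++DF\cdot X^+=X\circ(\id+F).
\end{equation}
All substitutions below are symmetric and satisfy the hypotheses of Lemma \ref{comp}(i), so they preserve the norm inequality in (H1). We call the planets with $N\leq n<N_+$ \emph{new}. Until the end of the proof, ``active'' means $n<N$.

\textbf{Step 1. A Newton step for the active blocks.}
Let $\partial=\sum_{n<N}(\omega_n+y_n)\cdot\partial_{\theta_n}$. Consider a monomial with $k\neq0$ that is kept by $\Gamma_n$, where $n$ is active. By Lemma \ref{div}(b),
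\[
|k\cdot\omega|\geq N^{-11A}\geq2|k|r.
\]
The expansion of $1/(k\cdot(\omega+y))$ in powers of $y$ involves only blocks with $k_i\neq0$, so it does not change the weight of the monomial. Hence $\partial^{-1}$ has norm at most $2N^{11A}$ on the span of such monomials.

Since $P_n^y$ is odd, $\langle\Gamma_nP_n^y\rangle=0$. We solve the homological equations by
\[
F_n^y=\partial^{-1}\Gamma_nP_n^y-\langle\Gamma_nP_n^\theta\rangle,\qquad F_n^\theta=\partial^{-1}\big(\Gamma_nP_n^\theta+F_n^y\big)
\]
for active $n$, and put $F_n=0$ otherwise. Then $F^\theta$ is odd, $F^y$ is even, $F$ depends only on the active blocks, and $\|F_n\|\leq N^{23A}\epsilon$. By \eqref{push}, the new error $P^+$ of the active blocks satisfies
\[
P_n^++DF_n\cdot P^+=\big(P_n\circ(\id+F)-P_n\big)+(P_n-\Gamma_nP_n).
\]

Lower $\rho$ by $\delta$, and lower the active radii to $r/2$. Lemma \ref{comp}(ii) applies with $\tau=2N^{83A}\epsilon$. It bounds the first term on the right by $2\tau\epsilon$. It also shows that the operator $G\mapsto DF\cdot G$ has norm at most $\tau$ in the new norms. With Lemma \ref{comp}(iii) we get
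\begin{equation}\label{step1}
\|P_n^+\|\leq2(2\tau\epsilon+\epsilon^4)\leq\epsilon^{3/2}.
\end{equation}
The next two steps change only the new blocks. So Lemma \ref{comp}(ii) also gives \eqref{old}.

\textbf{Step 2. Averaging for the new planets.}
Let $\Phi$ be the composition of all substitutions made so far. It is the identity on the new blocks. So a new planet satisfies \eqref{planet} with $P_n$ replaced by $P_n\circ\Phi$, and with the same bound.

We make $600$ substitutions, indexed by $t=0,\dots,599$. At each one we lower $\rho$ by $\delta$. We also lower the radii in equal steps, from $r/2$ to $r/4$ on the active blocks and from $1/2$ to $1/4$ on the new blocks. Put
\[
\pi_t=N^{5-2A}N^{(9-2A)t},\qquad L_n=\big((\nu_n,0),0\big).
\]
We claim that after $t$ substitutions the field of each new block is
\begin{equation}\label{avg}
L_n+Z_{n,t}+P_{n,t},\qquad\|P_{n,t}\|\leq\pi_th_n,\qquad\|Z_{n,t}\|\leq2\pi_0h_n.
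\end{equation}
Here $Z_{n,t}$ has only $\theta$-components, and it depends only on $y_n$ and the active actions. For $t=0$ this holds with $Z_{n,0}=0$.

Assume \eqref{avg}, and let $\partial_n=\partial+\nu_n\partial_{\ell_n}$. A monomial of $\Gamma_nP_{n,t}$ has Fourier index $k=(k',k_\ell,k_\varpi)$, where $k'$ is supported in the active blocks and $w_\emptyset(k')\leq B$. Its divisor is $k'\cdot(\omega+y)+k_\ell\nu_n$. There are three cases.

\textbf{Case 1.} $k'\neq0$. Then $|k'\cdot\omega|\geq N^{-1}$ by Lemma \ref{div}(a). The rest of the divisor has norm at most $N^3r+Cn^2Bh_n\leq(2N)^{-1}$. So the inverse of the divisor has norm at most $2N\leq h_n^{-1}$.

\textbf{Case 2.} $k'=0$ and $k_\ell\neq0$. Then the inverse has norm at most $Ch_n^{-1}$.

\textbf{Case 3.} $k'=0$ and $k_\ell=0$. Then rotation invariance forces $k_\varpi=0$, so $k=0$.

In the first two cases the division does not change $w_{\{n\}}$. Hence $\partial_n^{-1}$ has norm at most $C/h_n$ on these monomials. For each new $n$ we set
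\begin{align*}
F_n^y&=\partial_n^{-1}\Gamma_nP_{n,t}^y,\\
F_n^\theta&=\partial_n^{-1}\Big(\Gamma_nP_{n,t}^\theta-\langle\Gamma_nP_{n,t}^\theta\rangle+(\nu_n'F_n^\xi,0)\Big),\\
Z_{n,t+1}&=Z_{n,t}+\langle\Gamma_nP_{n,t}\rangle.
\end{align*}
All other blocks of $F$ are zero. Then $\|F_n\|\leq C\pi_t$, and $F_n$ depends only on block $n$ and the active blocks. Since $n^2/\delta\leq N^{12/5}/\delta$, Lemma \ref{comp}(ii) applies with $\tau=N^3\pi_t$.

The errors of the active blocks are only composed with $\id+F$, so they still obey \eqref{step1}. Write the new field of block $n$ as $L_n+W_n$. Let $D_n$ be the differential in the variables of block $n$. By \eqref{push},
\[
W_n+D_nF_n\cdot W_n=Z_{n,t+1}+E_n,
\]
where $E_n$ is the sum of four terms:
\begin{itemize}
\item the second order Taylor remainder of $\nu_n$, of norm at most $C\pi_t^2h_n$;
\item the change of $Z_{n,t}+P_{n,t}$ under composition, of norm at most $6\tau\pi_0h_n$;
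\item $P_{n,t}-\Gamma_nP_{n,t}$, of norm at most $\epsilon^3\pi_th_n$;
\item minus the derivative of $F_n$ along the errors of the active blocks, of norm at most $C\pi_t\epsilon^{3/2}/r$.
\end{itemize}
The operator $D_nF_n$ has norm at most $\tau$. So $P_{n,t+1}=W_n-Z_{n,t+1}$ satisfies
\[
\|P_{n,t+1}\|\leq C\Big(N^3\pi_0+\epsilon^3+\frac{\epsilon^{3/2}}{rh_n}\Big)\pi_th_n\leq\pi_{t+1}h_n.
\]
This proves \eqref{avg} for all $t\leq600$. Summing the bounds on $F_n$ gives \eqref{new}.

Write $Z_n=Z_{n,600}$. Since $A\geq20$ and $n<N^{6/5}$, we have
\begin{equation}\label{step2}
\|P_{n,600}\|\leq\epsilon^2,\qquad\|Z_n-\langle\Gamma_n(P_n\circ\Phi)\rangle\|\leq2\pi_1h_n\leq n^{-5A/2}h_n.
\end{equation}

\textbf{Step 3. The twist of a new planet.}
Let $y'$ denote the active actions, and put
\[
\Omega_n(y_n,y')=(\nu_n,0)+Z_n^\theta.
\]
Then $\|\Omega_n\|\leq1$ and $\|Z_n\|\leq2n^{5-2A}h_n$. We evaluate the second component at $y'=0$ by means of \eqref{split}.

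The functions $J_n\circ\Phi$ and $K_n\circ\Phi$ do not depend on block $n$, so the means of the products in \eqref{split} factor. Since $\Phi$ commutes with the rotations, $\langle K_n\circ\Phi\rangle=0$. The value of $\langle J_n\circ\Phi\rangle$ at $y=0$ is an average of $J_n$ over real points, so it lies between $c$ and $CN_0^2$. The truncation $\Gamma_n$ keeps all monomials in $y_n$ alone. By \eqref{split} and \eqref{step2}, for $|\xi_n|,|\eta_n|\leq1/4$,
\begin{equation}\label{prec}
\Omega_n^\varpi(y_n,0)=\frac{\kappa_n}{\nu_na_n^5(1-e_n^2)^2}+O(n^{-5A/2}h_n),\qquad c\leq\kappa_n\leq CN_0^2.
\end{equation}

Let $\mathcal D=\partial_{y_n}\Omega_n(0,0)$. By \eqref{scal}, \eqref{prec} and Cauchy's estimates,
\begin{gather*}
cn^{-2}h_n\leq|\mathcal D_{11}|\leq Cn^{-2}h_n,\qquad|\mathcal D_{22}|\geq cn^{-2A-4}h_n,\\
|\mathcal D_{12}|+|\mathcal D_{21}|+|\mathcal D_{22}|\leq Cn^{5-2A}h_n.
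\end{gather*}
Thus $|\det\mathcal D|\geq cn^{-2A-6}h_n^2$, and
\begin{equation}\label{twist}
\|\mathcal D^{-1}\|\leq Cn^{7A/2+4}\leq n^{4A}.
\end{equation}

\textbf{Step 4. The new frequencies.}
We choose the $\omega_n$ of the new planets in increasing order of $n$, in the squares
\[
\Omega_n(0,0)+[0,n^{-9A}]^2.
\]
Let $k$ be supported in the blocks $i\leq n$, with $k_n\neq0$. The values of $\omega_n$ that violate \eqref{dio} for this $k$ fill a fraction at most $2n^{9A}\prod d_i(k_i)^{-1}$ of the square. The sum of these fractions over all such $k$ is at most $Cn^{-A}<1$. So (H3) can be achieved at stage $s+1$.

It remains to use the frequencies as action variables. We solve
\begin{equation}\label{inv}
\Omega_n(Y_n,y')=\omega_n+\tilde y_n
\end{equation}
for a real series $Y_n(\tilde y_n,y')$, with radius $r_+$ in both arguments. Consider the map
\[
Y\mapsto Y-\mathcal D^{-1}\big(\Omega_n(Y,y')-\omega_n-\tilde y_n\big)
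\]
on the ball $\|Y\|_{\{n\}}\leq4n^{-5A}$. We have $r_+/r=N^{-12A}\leq N^{-A}n^{-9A}$. By \eqref{twist}, the image of $0$ has norm at most
\[
n^{4A}\big(n^{-9A}+r_++4r_+/r\big)\leq2n^{-5A}.
\]
The Lipschitz constant of the map is at most $Cn^{4A}(n^{-5A}+r_+/r)\leq1/2$. So \eqref{inv} has a solution in the ball.

We substitute $y_n=Y_n(\tilde y_n,y')$ for all new $n$, which Lemma \ref{comp}(i) allows. Then
\[
\dot\theta_n=\omega_n+\tilde y_n+P^\theta_{n,600},\qquad\dot{\tilde y}_n=\partial_{y_n}\Omega_n\cdot\dot y_n+\partial_{y'}\Omega_n\cdot\dot y'.
\]
We lower $\rho$ by one more $\delta$ and use Lemma \ref{comp}(ii), \eqref{step1} and \eqref{step2}. The errors of all blocks $n<N_+$ are at most
\[
C\big(\epsilon^2+\epsilon^{3/2}/r\big)\leq CN^{-390A}\leq\epsilon_+.
\]
In total we have lowered $\rho$ by $602\delta$. The composition $\Phi_{s+1}$ of all the substitutions satisfies (H1) and (H2).
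\end{proof}

\subsection{Convergence}
Lemma \ref{iter} yields all the stages and a frequency vector $\omega=(\omega_n)$. By \eqref{dio}, its components are rationally independent. By \eqref{old} and \eqref{new}, each $\Phi_s^n(\cdot,0)$ converges in the norm with $\rho=\rho_0/2$ to a limit
\[
\Phi_*^n(\theta)=(\theta_n+u^n(\theta),v^n(\theta)),
\]
and
\begin{equation}\label{limit}
\|u^1\|\leq N_0^{-1},\qquad\|u^n\|\leq n^{-A}\quad(n\geq N_0).
\end{equation}
Applying (H1) to $f=y_n$, we see that $\|v^n\|$ is at most the initial radius of block $n$.

Let $X$ be the vector field of Lemma \ref{field}. If $n$ is active at stage $s$, then (H2) and Lemma \ref{comp}(ii) give, for real $\theta$,
\[
X_n(\Phi_s(\theta,0))=\omega\cdot\partial_\theta\Phi_s^n(\theta,0)+O(\epsilon_s/r_s).
\]
Each $X_n$ is given by an absolutely convergent series, so it is continuous in the product topology. We integrate along $\theta+\omega t$ and let $s\to\infty$. It follows that $t\mapsto\Phi_*(\theta+\omega t)$ solves \eqref{jacobi} for every $\theta$.

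\subsection{Proof of Theorem \ref{main}}
\begin{proof}
Let $\mathcal E$ be the image of $\Phi_*$. We recover the positions from
\[
q_n=x_n-\sum_{l\geq n}\frac{m_l}{M_l}x_l,\qquad x_0=0.
\]
By \eqref{tail}, this series and its first two time derivatives converge uniformly, and the barycentre is at the origin. Let $f_n$ be the right side of \eqref{newton}. Equation \eqref{jacobi} says that the differences $\ddot q_n-f_n$ do not depend on $n$. Since $\sum m_n\ddot q_n=0=\sum m_nf_n$, these differences vanish. So \eqref{newton} holds.

Assertion (1) follows from $\|v^n\|\leq1/2$, \eqref{scal}, \eqref{gap} and Lemma \ref{core}(c).

For (2), write the osculating angles on $\mathcal E$ as $\theta+\hat u(\theta)$. Then $\hat u^n=u^n$ for the planets, and $\|\hat u^1\|\leq C\beta+N_0^{-1}$ by Lemma \ref{core}(c). Let $j$ be the largest block in the support of $k$. Then $|k|\leq j^2\sum_i|k_i|/i^2$. If $j\neq n$, the weight $w_{\{n\}}(k)$ also contains $\ln^\sigma j$. Therefore
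\[
|k|\,e^{-\rho_0w_{\{n\}}(k)/2}\leq Cn^2.
\]
Let $d$ be the supremum of the arc distances over all angles. By \eqref{limit}, $\hat u$ is $\frac12$-Lipschitz for the complete metric $d$. Hence $\id+\hat u$ is a bijection of the infinite torus. It is continuous in the product topology, which is compact and Hausdorff, so it is a homeomorphism. This proves (2).

In particular $\Phi_*$ is an embedding, and it conjugates the linear flow $\theta+\omega t$ to the flow on $\mathcal E$. The sizes of the frequencies follow from \eqref{prec} and the choice in Step 4. This proves (3).
\end{proof}

\section{Appendix}
The first lemma is the counting estimate behind \eqref{idea}. It is taken from \cite{C}, and we include a short proof.

\begin{lem}\label{count}
Let $\sigma>1$, let $B\geq3$, and let $S$ be a set of integers $n\geq2$ with $\sum_{n\in S}\ln^\sigma n\leq B$. Then
\[
\sum_{n\in S}(\ln n+\ln B)\leq\frac{C(\sigma)B}{\ln^{\sigma-1}B}.
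\]
\end{lem}
\begin{proof}
The elements $n\leq\sqrt B$ contribute at most $2\sqrt B\ln B$. Each of the others satisfies
\[
\ln n+\ln B\leq3\ln n\leq3\big(\tfrac12\ln B\big)^{1-\sigma}\ln^\sigma n.
\]
Sum these bounds.
\end{proof}

The second lemma concerns the bodies $0,\dots,p$ alone.

\begin{lem}\label{core}
There are constants $\rho_0\in(0,1/10]$ and $c_*>0$ with the following property. For every $M$ and all sufficiently small $\beta>0$, the isolated core has real analytic coordinates $(\theta_1,y_1)$ on
\[
|\mathrm{Im}\,\theta_1|<2\rho_0,\qquad|y_1|<\beta^{c_*},
\]
in which the reflection and the rotations act as in Section 2, and such that:

{\rm(a)} $\dot\theta_1=\omega_1+y_1+O(\beta^M)$ and $\dot y_1=O(\beta^M)$;

{\rm(b)} $|k\cdot\omega_1|\geq\beta^{c_*}|k|^{-2p-1}$ for all $k\neq0$;

{\rm(c)} the $x_i$, and the derivatives of $(\theta_1,y_1)$ with respect to the $\dot x_i$, are $O(\beta^{-c_*})$. The angles $\theta_1$ differ from the osculating angles by $O(\beta)$. At real points there is no collision and $|x_1|\geq1/4$.
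\end{lem}
\begin{proof}
Let $\mu_i=m_iM_i^-/M_i$. Use the Delaunay actions
\[
\mu_i\sqrt{M_ia_i}=\beta^{-\gamma_i}\Lambda_i,\qquad\mu_i\sqrt{M_ia_i(1-e_i^2)}=\beta^{-\gamma_i}G_i,
\]
conjugate to $\ell_i$ and $\varpi_i$. Here $\gamma_1=0$ and $\gamma_2=1$, and each further $\gamma_i$ is an integer chosen large in terms of the previous ones, independently of $M$. Put $\hat a_i=\beta^{2\gamma_i}a_i$. We work in a small complex neighbourhood of $\hat a_i=1$, $e_i=1/2$, and in a fixed strip in the angles.

In the scaled variables the Poisson bracket is $\sum_i\beta^{\gamma_i}\{\cdot,\cdot\}_i$. The Hamiltonian is $\sum_{i=1}^p(H_i+U_i)$, where
\[
H_i=-\beta^{2\gamma_i}\frac{\mu_i^3M_i^2}{2\Lambda_i^2},\qquad U_i=m_i\Big(\frac{M_i^-}{|x_i|}-\sum_{j<i}\frac{m_j}{|q_i-q_j|}\Big),\qquad U_1=0.
\]
It is analytic in $\beta$ at $0$. Put $\lambda_i=6\gamma_i-4\gamma_{i-1}$. For $i\geq2$, the Legendre expansion gives
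\[
U_i=-m_i\mu_{i-1}\frac{|x_{i-1}|^2}{|x_i|^3}\Big(\frac14+\frac34\cos2\psi\Big)+O(\beta^{\lambda_i+1}),
\]
where $\psi$ is the angle between $x_{i-1}$ and $x_i$. The term with $\cos2\psi$ has zero mean in $\ell_i$. So the mean of $U_i$ over $\ell_{i-1}$ and $\ell_i$ is $\beta^{\lambda_i}(W_i+O(\beta))$, with
\begin{align*}
W_i&=-\frac{m_i\mu_{i-1}}{4}\,\frac{\hat a_{i-1}^2\big(1+\frac32e_{i-1}^2\big)}{\hat a_i^3(1-e_i^2)^{3/2}}\\
&=-C_i(\Lambda)\,\big(5\Lambda_{i-1}^2-3G_{i-1}^2\big)\,G_i^{-3},\qquad C_i(\Lambda)>0.
\end{align*}

\textbf{1. Removing one angle.}
We ignore terms $O(\beta^M)$ throughout. Suppose that a Hamiltonian $H$ does not depend on certain angles, and let $\phi$ be another angle. Suppose that, for all $S$ independent of the former angles,
\[
\{S,H\}=\beta^j\big(\nu\,\partial_\phi S+O(\beta)\big),
\]
where $\nu$ is a nonvanishing function of the actions. Suppose finally that the $\phi$-dependent part of $H$ is $O(\beta^{j'})$, with $j'>j$.

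Divide a primitive in $\phi$ of this part by $\beta^j\nu$. This gives a generator of size $O(\beta^{j'-j})$, whose time-one map replaces $H$ by its mean over $\phi$ plus $O(\beta^{j'+1})$. The hypotheses persist with $j'+1$ in place of $j'$. So finitely many such maps remove $\phi$, with an arbitrarily small loss of domain when $\beta$ is small. The generators are odd and rotation invariant, so the maps are symmetric.

\textbf{2. Three bodies.}
We remove $\ell_1$ with $(j,j')=(0,6)$, and then $\ell_2$ with $(j,j')=(3,6)$. The Hamiltonian becomes
\[
H_1+H_2+\beta^6(W_2+O(\beta)).
\]
Since $\partial_{G_1}W_2\neq0$, we can next remove $\varpi_1$ with $(j,j')=(6,7)$. By rotation invariance, $\varpi_2$ disappears too. The result $\bar H_2$ depends only on the actions and still has the displayed form.

The frequencies of $\ell_1,\ell_2,\varpi_1,\varpi_2$ have exact orders $\beta^0,\beta^3,\beta^6,\beta^7$.The Hessian of $W_2$ in $(G_1,G_2)$ has diagonal entries of opposite signs, so it is invertible. The $\Lambda$-block of the Hessian of $\bar H_2$ has inverse $O(\beta^{-2})$, and the mixed entries are $O(\beta^6)$. Taking the Schur complement, we see that the full Hessian has inverse $O(\beta^{-6})$.

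\textbf{3. More bodies.}
Let $i\geq3$. Suppose that the bodies before $i$ have been brought to a normal form $\bar H_{i-1}$ whose frequencies have distinct exact orders in $\beta$, and whose Hessian has inverse $O(\beta^{-\lambda_{i-1}})$. Choose $\gamma_i$ so large that $3\gamma_i$ exceeds all these orders and $\lambda_i>\max(3\gamma_i,\lambda_{i-1})$.

We remove the earlier angles from the fastest to the slowest, and then $\ell_i$, each time with $j'=\lambda_i$. By rotation invariance $\varpi_i$ disappears, and we obtain
\[
\bar H_i=\bar H_{i-1}+H_i+\beta^{\lambda_i}(W_i+O(\beta)).
\]
The earlier frequencies keep their orders. The two new ones have exact orders $\beta^{3\gamma_i}$ and $\beta^{\lambda_i+\gamma_i}$.

In the Hessian, the diagonal entries for $\Lambda_i$ and $G_i$ have exact orders $\beta^{2\gamma_i}$ and $\beta^{\lambda_i}$. All new off-diagonal entries are $O(\beta^{\lambda_i})$. So the inverse is $O(\beta^{-\lambda_i})$, and the induction continues.

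\textbf{4. The frequency.}
Let $\Omega$ be the frequency map of $\bar H_p$, and put $\chi=\lambda_p+\gamma_p$. The map $\Omega$ is bounded, and its differential has inverse $O(\beta^{-\chi})$. Hence $\Omega$ has a holomorphic inverse on a ball of radius $c\beta^{2\chi}$.

Take a real cube of side $\beta^{2\chi+1}$ at the centre of this ball, and put $c_*=2\chi+2$. The points of the cube that violate (b) fill a fraction at most
\[
C\beta\sum_{k\in\mathbb Z^{2p}\setminus\{0\}}|k|^{-2p-1}<1.
\]
Choose $\omega_1$ among the other points. Let $\theta_1$ be the normalized angles, and let $y_1=\Omega-\omega_1$. This gives (a) and (b).

The normalizing map is $O(\beta)$-close to the identity. We have $x_i=O(\beta^{-2\gamma_i})$, and the velocities scale like $\beta^{\gamma_i}$. At real points $|x_i|$ is comparable to $\beta^{-2\gamma_i}$, and $|x_1|$ is at least $a_1(1-e_1)\geq1/4$. This gives (c).
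\end{proof}

\end{document}
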